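\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Spherical maximal functions and fractal measures]{Spherical maximal functions and fractal measures in $\R^d$, $d\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge 3$ and $1<\alpha\le d$ we determine the exact range of $p$ for which the local spherical maximal operator $M$ maps $L^p(\R^d)$ to $L^p(\nu)$ for all $\alpha$-dimensional measures $\nu$. The critical exponent is piecewise linear in $\alpha$, with a plateau to the left of each integer. In particular, Stein's range $p>\frac{d}{d-1}$ persists if and only if $\alpha\ge d-1+\frac1{d-1}$. We deduce the largest possible Hausdorff dimension of the set where $Mf=\infty$ for $f\in L^p$, $p<2$. The proof is based on the sizes of multiple intersections of annuli and on a bound for the number of tangent $(d-1)$-tuples of spheres.
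\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns the size of the spherical maximal function on sets of fractional dimension. For a Borel function $f$ on $\R^d$ let
\[
Mf(x)=\sup_{1\le t\le 2}\int_{S^{d-1}}|f(x+t\omega)|\,d\omega .
\]
By the theorems of Stein \cite{St} for $d\ge3$ and Bourgain \cite{Bo} for $d=2$, the operator $M$ is bounded on $L^p(\R^d)$ exactly when $p>\frac d{d-1}$. For such $p$ the set where $Mf=\infty$ has measure zero. To find out how large it can be, one replaces Lebesgue measure by a measure $\nu$ for which
\[
[\nu]_\alpha=\sup_{x,\ 0<r\le1}r^{-\alpha}\nu(B(x,r))
\]
is finite. The problem is to find the $p$ for which
\begin{equation}\label{goal}
\|Mf\|_{L^p(\nu)}\le C_{d,\alpha,p}\,[\nu]_\alpha^{1/p}\|f\|_{L^p(\R^d)}
\end{equation}
holds for all such $\nu$ and all continuous $f$.

Inequalities of this kind were studied by Iosevich, Krause, Sawyer, Taylor and Uriarte-Tuero \cite{IK}, and by Ham, Ko and Lee \cite{HKL}, who found the critical exponent $4-\alpha$ in the plane for $\alpha$ not too close to $1$. They are closely related to packing problems for spheres \cite{Ob,W3} and to Nikodym maximal functions for spheres \cite{CDK}. A thin annulus shows that \eqref{goal} fails for all finite $p$ if $\alpha<1$, and we assume $\alpha>1$.

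In dimensions $d\ge3$ the standard approach to \eqref{goal} goes through $L^2$ estimates for the wave equation. In $\R^3$ the sharp estimate is due to Cho, Ham and Lee \cite{CHL}.

\begin{known}\label{chl}
Let $1<\beta\le 3$ and let $m$ be a measure on the unit ball of $\R^3\times\R$. If $\lambda\ge1$ and $\widehat f$ is supported in $\{|\xi|\le\lambda\}$, then for every $\epsilon>0$
\[
\int|e^{\pm it|D|}f(x)|^2\,dm(x,t)\lesssim_\epsilon[m]_\beta\,\lambda^{\frac{5-\beta}2+\epsilon}\|f\|_2^2 .
\]
\end{known}

Interpolation with the trivial $L^1$ bound gives \eqref{goal} in $\R^3$ for $p>\frac{\alpha+3}{\alpha+1}$. In higher dimensions the same method gives $p>1+\frac1\alpha$ if $\alpha\le\frac{d-1}2$. As we will see, neither range is optimal unless $\alpha$ is an integer. To our knowledge, for $d\ge3$ the optimal range was not known for any non-integer $\alpha>1$.

We solve the problem in all dimensions $d\ge3$. Throughout the paper we write
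\[
\alpha=k+b,\qquad k\in\{1,\dots,d-1\},\quad 0<b\le1,
\]
and we define
\[
p_d(\alpha)=
\begin{cases}
1+\max\Big(\dfrac{1-b}{k},\ \dfrac1{k+1}\Big),& k\le d-3,\\[3mm]
1+\max\Big(\dfrac{2-b}{d+k-2},\ \dfrac2{d+k-1}\Big),& k=d-2\text{ or }k=d-1.
\end{cases}
\]

\begin{theorem}\label{main}
Let $d\ge3$, $1<\alpha\le d$ and $1\le p<\infty$. Then \eqref{goal} holds if and only if $p>p_d(\alpha)$.
\end{theorem}

The function $p_d$ is continuous and nonincreasing, from $2$ to $\frac d{d-1}$. It takes the value $\frac d{d-1}$ exactly when $\alpha\ge d-1+\frac1{d-1}$. In three dimensions,
\[
p_3(\alpha)=
\begin{cases}
\max\big(\frac{5-\alpha}2,\frac53\big),&1<\alpha\le2,\\[1mm]
\max\big(\frac{7-\alpha}3,\frac32\big),&2<\alpha\le3 .
\end{cases}
\]

\begin{corollary}\label{dimcor}
Let $d\ge3$ and $1\le p<2$. The largest Hausdorff dimension of $\{x:Mf(x)=\infty\}$, over all Borel functions $f\in L^p(\R^d)$, is $\max\{\alpha:p_d(\alpha)\ge p\}$.
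\end{corollary}

\begin{remark}
This dimension is a discontinuous function of $p$. In $\R^3$ it equals $7-3p$ for $\frac32\le p\le\frac53$ and $5-2p$ for $\frac53<p<2$, so it drops from $2$ to $\frac53$ at $p=\frac53$. We prove nothing new in the plane.
\end{remark}

Our starting point is the geometric argument that Cladek \cite{Cl} used to go beyond the radial multiplier theorem of Heo, Nazarov and Seeger \cite{HNS}. That argument combines two facts. The scalar product of two oscillating annuli is negligible unless the annuli are tangent, and the intersection of three annuli carries information that intersections of pairs do not. Her bound for intersections in $\R^4$ is reduced to $\R^3$ by slicing.

We use these principles for as many as $d$ annuli of arbitrary radii, and we slice along the intersections themselves. For $\alpha\le d-2$ this reduces Theorem \ref{main} to integrals over simplices spanned by the centers. For $\alpha>d-2$ tangencies matter. We count tangent $(d-1)$-tuples of spheres by applying Theorem \ref{chl} inside the intersection of $d-3$ of them. For $d-2<\alpha\le d-1$ we also apply Wolff's circular maximal theorem inside the intersection of $d-2$ of them.

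Several other ideas are borrowed. Intersections of annuli were used for circular maximal functions by Kolasa and Wolff \cite{KW} and Schlag \cite{Sc}, and for Stein's theorem by Hickman and Jan\v car \cite{HJ}. The link between simplices and plane transforms goes back to Drury \cite{Dr} and Christ \cite{Ch}. Lemma \ref{plane} is a version of a theorem of D\k{a}browski, Orponen and Villa \cite{DOV}.

Section \ref{prelim} reduces Theorem \ref{main} to a discretized inequality and gives the counterexamples. Sections \ref{simplices} and \ref{tangencies} contain the estimates for simplices and for tangencies, and Section \ref{proof} proves the discretized inequality. Two geometric lemmas are proved in the appendix.

\section{Preliminaries and reductions}\label{prelim}

Implicit constants may depend on $d$, $\alpha$, $\epsilon$ and the exponents involved, but not on measures or scales. We write $\|m\|$ for the total mass of a measure $m$, and $V^r$ for the open $r$-neighborhood of a set $V$.

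\subsection*{Discretization}
A \emph{sphere} is a pair $z=(x,\tau)$, identified with the zero set of
\[
Q_z(y)=|y-x|^2-\tau .
\]
For $u\in\R$ put $z+u=(x,\tau+u)$, so that $Q_{z+u}=Q_z-u$. A measure $\mu$ on $\{|x|\le1\}\times[\frac12,5]$ is \emph{admissible} if its image $\nu$ under $z\mapsto x$ satisfies $[\nu]_\alpha\le1$. Then $\|\mu\|=\|\nu\|\lesssim1$, and
\begin{equation}\label{flats}
\nu(V^r)\lesssim r^{\alpha-j}\qquad\text{for every affine $j$-plane $V$, $j\le k$.}
\end{equation}
In particular, for $n\le k+2$, $\nu^n$-almost every $n$-tuple of centers is affinely independent. We discard dependent tuples without comment.

For $0<\delta\le\frac12$ let $\phi_\delta=(2\delta)^{-1}\chi_{[-\delta,\delta]}$ and
\[
G_\delta(y)=\int\phi_\delta(Q_z(y))\,d\mu(z).
\]
Whenever $G_\delta$ is considered, $\mu$ is admissible and carried by $\{1\le\tau\le4\}$. Two related measures will be useful. Let $\mu_\delta$ be the image of $\phi_\delta(u)\,du\,d\mu(z)$ under $(z,u)\mapsto z+u$. It is admissible, with the same $\nu$. Let $\mu^y$ be the image of $\phi_\delta(Q_z(y))\,d\mu(z)$ under $z\mapsto z+Q_z(y)$. It is carried by the spheres through $y$ and has mass $G_\delta(y)$.

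\subsection*{Multiple intersections of annuli}
Let $\bz=(z_1,\dots,z_n)$, $1\le n\le d-1$, be spheres with affinely independent centers. Let $V$ be the affine span of the centers, and let $V^\perp$ be the space of vectors orthogonal to $V$, which has dimension $d-n+1$. Put
\[
\Delta=|(x_2-x_1)\wedge\dots\wedge(x_n-x_1)|=h_2\cdots h_n,
\]
where $h_i$ is the distance from $x_i$ to the affine span of $x_1,\dots,x_{i-1}$. For $n=1$ we put $\Delta=1$.

There is a unique point $c=c(\bz)\in V$ at which all the $Q_{z_i}$ take the same value. Call this value $-R(\bz)$, and put $\rho=\rho(\bz)=R(\bz)_+^{1/2}$. Note that $R\le\tau_1$. The spheres have a common point if and only if $R\ge0$, and their intersection is then $c+\rho S$, where $S$ is the unit sphere of $V^\perp$. The following formula is proved in the appendix.

\begin{lemma}\label{geom}
For every Borel function $F\ge0$ on $\R^d$,
\[
\int F(y)\,dy=\frac{1}{2^n\Delta}\int_{\{u\in\R^n:\,R>0\}}\rho^{d-n-1}\int_SF(c+\rho\omega)\,d\omega\,du,
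\]
where $R,\rho,c$ are evaluated at $(z_1+u_1,\dots,z_n+u_n)$. In the inner integral $Q_{z_i}(c+\rho\omega)=u_i$.
\end{lemma}

Integrating over $\bz$ gives, for $n\le\min(k+2,d-1)$ and $F\ge0$,
\begin{equation}\label{slice}
\iint F(y,\bz)\,d(\mu^y)^n(\bz)\,dy
=2^{-n}\int_{R>0}\frac{\rho^{d-n-1}}{\Delta}\int_SF(c+\rho\omega,\bz)\,d\omega\,d\mu_\delta^n(\bz).
\end{equation}

Suppose that $\rho(\bz)>0$, and let $z=(x,\tau)$ be one more sphere, with $x\notin V$. Write the projection of $x-c$ to $V^\perp$ as $he$, where $h=\dist(x,V)$ and $e\in S$. Put $s=(\rho^2+Q_z(c))/(2\rho h)$. Then
\begin{equation}\label{trace}
Q_z(c+\rho\omega)=\rho^2(|\omega|^2-1)+2\rho h\,(s-\omega\cdot e),\qquad\omega\in V^\perp .
\end{equation}
We call $h,e,s$ the \emph{parameters of $z$ relative to $\bz$}. From the definition and \eqref{trace},
\begin{equation}\label{params}
s(z+u)=s(z)-\frac u{2\rho h},\qquad R(\bz,z)=\rho^2(1-s^2).
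\end{equation}
We will often use that $s\mapsto(1-s^2)_+$ is $2$-Lipschitz.

\subsection*{The discretized $L^q$ inequality}
Let $q_d(\alpha)>2$ be the exponent conjugate to $p_d(\alpha)$. Most of the paper is devoted to the next proposition.

\begin{proposition}\label{mainprop}
If $1\le q<q_d(\alpha)$ and $\epsilon>0$, then $\int G_\delta^q\lesssim\delta^{-\epsilon}\|\mu\|$.
\end{proposition}

To remove the factor $\delta^{-\epsilon}$ we need a small gain in $L^2$. Such a gain is known \cite{Ob}, and we prove the following form of it in Section \ref{proof}.

\begin{lemma}\label{L2}
There is $\epsilon_0>0$ such that $\int|G_\delta-G_{2\delta}|^2\lesssim\delta^{\epsilon_0}\|\mu\|$ for $\delta\le\frac14$.
\end{lemma}

\begin{proof}[Proof of \eqref{goal} for $p>p_d(\alpha)$, given Proposition \ref{mainprop} and Lemma \ref{L2}]
Let $2\le q<q_d(\alpha)$. Apply H\"older's inequality between Lemma \ref{L2} and Proposition \ref{mainprop} with a larger exponent. This shows that $\|G_\delta-G_{2\delta}\|_q\lesssim\delta^{\epsilon_1}\|\mu\|^{1/q}$ for some $\epsilon_1>0$. Hence $\|G_\delta\|_q\lesssim\|\mu\|^{1/q}$ uniformly in dyadic $\delta$.

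Since $M$ is local, we may assume that $\nu$ is carried by the unit ball and that $[\nu]_\alpha=1$. Let $f$ be continuous and let $X=\{Mf>\lambda\}$. For $x\in X$ choose measurably a rational $t(x)\in[1,2]$ at which the integral defining $Mf(x)$ exceeds $\lambda$. Let $\mu$ be the image of $\nu|_X$ under $x\mapsto(x,t(x)^2)$. Then
\[
\lambda\,\nu(X)\lesssim\lim_{\delta\to0}\int|f|\,G_\delta\lesssim\|f\|_{q'}\,\nu(X)^{1/q}.
\]
So $M$ is of weak type $(q',q')$. Interpolation with $L^\infty$ completes the proof.
\end{proof}

\subsection*{Necessity}
Let $(j,b')$ be $(k+1,0)$, or $(k,b)$ if $b<1$. Write points as $y=(y',y'')\in\R^j\times\R^{d-j}$. Let $\Gamma\subset\R^{d-j}$ be a compact set that can be covered by $O(r^{-b'})$ balls of radius $r$ for each $r\le1$, and that carries a probability measure $m$ with $[m]_{b'}<\infty$. We may take a point or a Cantor set. Then
\[
X=\{x'\in\R^j:1\le|x'|\le\tfrac32\}\times\Gamma
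\]
carries a probability measure $\nu$ with $[\nu]_\alpha<\infty$.

If $k\le d-3$, let $t(x)=(1+|x'|^2)^{1/2}$, $N=j$, and
\[
E_\delta=\{y:|y'|<\delta,\ \big||y''-v|-1\big|<C\delta\text{ for some }v\in\Gamma\}.
\]
Then $|E_\delta|\lesssim\delta^{j+1-b'}$. For $x\in X$, the part of the sphere $|y-x|=t(x)$ on which $|y'|<\delta$ lies in $E_\delta$ and has area $\gtrsim\delta^N$.

If $k\ge d-2$, let $t(x)=|x'|$, $N=(d+j-2)/2$, and
\[
E_\delta=\{y:|y'|<C\delta,\ \dist(y'',\Gamma)<\delta^{1/2}\}.
\]
Then $|E_\delta|\lesssim\delta^{(d+j-b')/2}$. For $x\in X$, the sphere $|y-x|=t(x)$ passes through $(0,x'')$, with normal in $\R^j$. So $E_\delta$ contains a piece of it with $j-1$ sides $\approx\delta$ and $d-j$ sides $\approx\delta^{1/2}$, whose area is again $\gtrsim\delta^N$.

In both cases one of the choices of $(j,b')$ gives $|E_\delta|\lesssim\delta^{Np_d(\alpha)}$. Put
\[
f=\sum_{l\ge1}l^{-1}2^{lN}\chi_{E_{2^{-l}}} .
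\]
The coefficients grow geometrically, so the sum is pointwise comparable to the supremum of its terms. Thus $f\in L^p$ for $p\le p_d(\alpha)$, while $Mf\gtrsim\sum l^{-1}=\infty$ on $X$. As $f$ is an increasing limit of continuous functions, \eqref{goal} fails for $p\le p_d(\alpha)$.

\begin{proof}[Proof of Corollary \ref{dimcor}]
The example gives the lower bound, since $\dim X\ge\alpha$. For the upper bound, majorize $|f|$ by a lower semicontinuous $g\in L^p$. Then $Mg$ is lower semicontinuous, and \eqref{goal} holds for $g$ by monotone convergence if $p>p_d(\alpha)$. By Frostman's lemma the Borel set $\{Mg=\infty\}$ then has dimension at most $\alpha$.
\end{proof}

\section{Integrals over simplices}\label{simplices}

In this section $\nu$ is a measure on the closed unit ball with $[\nu]_\alpha\le1$. For a plane $V$ put
\[
U_\delta(V)=\sup_{r\ge\delta}r^{-1}\nu(V^r).
\]
Below, $V$, $\Delta$ and $h_n$ refer to the tuple over which we integrate.

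\begin{proposition}\label{simplex}
\textup{(i)} If $\beta>0$ and $\beta(1-b)<kb$, then for $0<\delta\le\frac12$
\[
\int U_\delta(V)^\beta\,\frac{d\nu^{k+1}}{\Delta}\lesssim\log(1/\delta)\,\|\nu\| .
\]
\textup{(ii)} If $n\in\{k,k+1\}$, $n\ge2$ and $0\le\gamma<k+1-n+\min(1,(n-1)b)$, then
\[
\int h_n^{-\gamma}\,\frac{d\nu^n}{\Delta}\lesssim\|\nu\| .
\]
\end{proposition}

We first treat measures on $\R^{k+1}$ and then project.

\subsection*{An estimate for plane transforms}
Let $0\le j\le k$, and let $dV$ be the invariant measure on affine $j$-planes in $\R^{k+1}$. Put $Xg(V)=\int_Vg$ and $\Theta_r(V)=r^{j-k-1}\nu(V^r)$.

\begin{lemma}\label{plane}
Let $\nu$ be a measure on $\R^{k+1}$ as above, let $2\le q<\infty$, and put $\kappa=j-(q-1)(1-b)$. For $0<r\le10$,
\[
\int\Theta_r^q\,dV\lesssim\|\nu\|\quad\text{if }\kappa>0,\qquad
\int\Theta_r^q\,dV\lesssim r^{\kappa-\epsilon}\|\nu\|\quad\text{if }\kappa\le0 .
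\]
\end{lemma}

\begin{proof}
We may assume that $r\le1$ is dyadic. Subscripts will denote $L^1$-normalized dilates. Let $\psi\in C_c^\infty$ satisfy $\widehat\psi(\xi)=O(|\xi|^k)$, and let $\sigma\le1$. Then $\nu*\psi_\sigma$ has bounded support and is $O(\sigma^{b-1})$, so $\|X(\nu*\psi_\sigma)\|_\infty\lesssim\sigma^{b-1}$. Plancherel's theorem and the standard bound $\int_{|\xi|\le L}|\widehat\nu|^2\lesssim L^{1-b}\|\nu\|$ for $L\ge1$ give
\[
\|X(\nu*\psi_\sigma)\|_2^2\approx\int|\widehat\nu(\xi)|^2|\widehat\psi(\sigma\xi)|^2|\xi|^{-j}\,d\xi\lesssim\sigma^{j+b-1}\|\nu\| .
\]
Hence $\|X(\nu*\psi_\sigma)\|_q^q\lesssim\sigma^\kappa\|\nu\|$.

Take $\varphi\in C_c^\infty$ with $\varphi\ge\chi_{B(0,2)}$, so that $\Theta_r\lesssim X(\nu*\varphi_r)$. Take $\Phi\in C_c^\infty$ with $\widehat\Phi=1+O(|\xi|^k)$, and write
\[
\varphi_r=\varphi_r*\Phi+\sum_{\substack{r\le\sigma<1\\ \sigma\text{ dyadic}}}\varphi_r*(\Phi-\Phi_2)_\sigma+(\varphi-\varphi*\Phi)_r .
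\]
The first term contributes $O(\|\nu\|)$ to the $L^q$ norm. The bound just proved applies to the others, with $\nu*\varphi_r$ in place of $\nu$ in the sum. Summing in $\sigma$ gives the lemma.
\end{proof}

We also need the Blaschke--Petkantschin formula \cite[Section 7.2]{SW}. It states that Lebesgue measure on $(\R^{k+1})^{j+1}$ is a constant multiple of $\Delta^{k+1-j}\,dx_1\cdots dx_{j+1}\,dV$, where now the $x_i$ range over the $j$-plane $V$. Since $k+1-j\ge1$, it follows that for $g\ge0$ supported in $B(0,10)$ and $F\ge0$,
\begin{equation}\label{BP}
\int F(V)\,\frac{g(x_1)\cdots g(x_{j+1})}{\Delta}\,dx\lesssim\int F\,(Xg)^{j+1}\,dV .
\end{equation}

\begin{proof}[Proof of Proposition \ref{simplex} when $d=k+1$]
Let $g_\sigma$ be the convolution of $\nu$ with the normalized indicator function of $B(0,\sigma)$. Note that $Xg_\sigma\lesssim\Theta_\sigma$.

(i) It suffices to prove, uniformly in $0<r\le4$, that
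\begin{equation}\label{fixedr}
\int\big(r^{-1}\nu(V^r)\big)^\beta\,\frac{d\nu^{k+1}}{\Delta}\lesssim\|\nu\| .
\end{equation}
Take $j=k$ and $q=k+1+\beta$, so that $\kappa=kb-\beta(1-b)>0$. If we replace $d\nu^{k+1}$ by $(g_\sigma\,dx)^{k+1}$, then by \eqref{BP}, H\"older's inequality and Lemma \ref{plane} the integral is $\lesssim\int\Theta_r^\beta\Theta_\sigma^{k+1}\,dV\lesssim\|\nu\|$. The integrand, extended by $0$ to dependent tuples, is lower semicontinuous. So we may let $\sigma\to0$.

(ii) Fix a dyadic $r\le1$, and consider the simplices whose smallest height lies in $(r,2r]$. Their barycentric coordinates $\lambda_i$ have gradients of length at most $1/r$. If $|v_i|\le r/2n$, the affine map $x\mapsto x+\sum\lambda_i(x)v_i$ therefore changes distances by factors in $[\frac12,\frac32]$. Thus moving each vertex by at most $r/2n$ changes $\Delta$ by a bounded factor and leaves the smallest height in $(r/2,3r]$.

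We may therefore replace $\nu$ by $g=g_{r/2n}$, and assume by symmetry that $h_n\in(r/2,3r]$. Use \eqref{BP} and Lemma \ref{plane} with $j=n-2$ and $q=n$, so that $\kappa=(n-1)b-1$. The integral of $1/\Delta$ over these simplices is
\[
\lesssim r^{-1}\int\nu(V^{4r})(Xg)^{n-1}\,dV\lesssim r^{k+2-n}\int\Theta_{4r}^n\,dV
\lesssim r^{k+1-n+\min(1,(n-1)b)-\epsilon}\|\nu\| .
\]
Multiply by $r^{-\gamma}$ and sum over $r$.
\end{proof}

\subsection*{Projection to $\R^{k+1}$}

\begin{proof}[Proof of Proposition \ref{simplex} when $d>k+1$]
Choose $\alpha'\in(k,\alpha)$ for which the hypothesis on $\beta$ or $\gamma$ still holds. Let $\pi$ be a random orthogonal projection of rank $k+1$, and put
\[
E_\pi=\Big\{x:\int|\pi(x-x')|^{-\alpha'}\,d\nu(x')\le C_0\Big\}.
\]
The expected value of $|\pi v|^{-\alpha'}$ is $O(|v|^{-\alpha'})$, and $\int|x-x'|^{-\alpha'}d\nu(x')\lesssim1$. So if $C_0$ is large, each $x$ lies in $E_\pi$ with probability at least $1-\frac1{2d}$. Consequently, for every finite measure on $l$-tuples, $l\le d$, there is a $\pi$ such that $E_\pi^l$ carries at least half of its mass.

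The measure $\nu'=\pi_*(\nu|_{E_\pi})$ satisfies $[\nu']_{\alpha'}\lesssim1$. Also, $\pi$ does not increase $\Delta$ or $h_n$, and it maps $V^r$ into $(\pi V)^r$. Truncating the integrand in (ii) to make the measure finite, we see that (ii) for $\nu$ follows from (ii) for $\nu'$.

For \eqref{fixedr}, put $w=\min(L,1/\Delta)$, $U=r^{-1}\nu(V^r)$, $U_\pi=r^{-1}\nu(V^r\cap E_\pi)$, and $J=\int U^\beta w\,d\nu^{k+1}<\infty$. Then $J$ is the mass of the measure $U^{\beta-1}w\,r^{-1}\chi_{V^r}(x_{k+2})\,d\nu^{k+2}$ on $\{U>0\}$. Since $U_\pi\le U$, we have $U^{\beta-1}U_\pi\le\frac14U^\beta+CU_\pi^\beta$. So for some $\pi$,
\[
J\le2\int_{E_\pi^{k+1}}U^{\beta-1}U_\pi\,w\,d\nu^{k+1}\le\frac J2+2C\int_{E_\pi^{k+1}}U_\pi^\beta\,\frac{d\nu^{k+1}}{\Delta}.
\]
The last integral is $O(\|\nu\|)$ by \eqref{fixedr} for $\nu'$. Let $L\to\infty$.
\end{proof}

\section{Counting tangencies}\label{tangencies}

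In this section $\alpha>d-2$. We put
\[
\gamma_0=k+2-d+\min(1,(d-2)b)\in(0,2],
\]
which is the limiting exponent in Proposition \ref{simplex}(ii) for $n=d-1$.

\subsection*{Balanced and tangent tuples}
We write $(d-1)$-tuples of spheres as $(\bz,z,z')$, where $\bz$ has length $d-3$. Suppose first that $d\ge4$. Let $h,e,s$ and $h',e',s'$ be the parameters of $z$ and $z'$ relative to $\bz$, and put $g=h(1-s^2)_+^{1/2}$, and likewise $g'$. Let
\[
Z(\bz)=\{z:0<h\le d\,\rho(\bz)\}.
\]
The tuple is \emph{$\delta$-balanced} if $z,z'\in Z(\bz)$, if
\[
h\le2h'+\delta^{1/2},\qquad g\le2g'+\delta^{1/2},
\]
and if the same inequalities hold with $z$ and $z'$ exchanged. If $d=3$, then $\bz$ is empty, $Z(\bz)$ is the set of all spheres, and every pair is balanced.

The tuple is \emph{$\delta$-tangent} if the affine span of its $d-1$ centers contains a point $y$ that lies on all spheres of $\bz$ and satisfies $|Q_z(y)|\le\delta$ and $|Q_{z'}(y)|\le\delta$. Let $\cT_\delta$ be the set of tuples that are both $\delta$-balanced and $\delta$-tangent.

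\begin{lemma}\label{facts}
\textup{(a)} For $\delta\le\frac12$, the set $Z(\bz)$ splits into $O(\log^2(1/\delta))$ classes such that $(\bz,z,z')$ is $\delta$-balanced whenever $z$ and $z'$ lie in the same class.

\textup{(b)} Any $d-1$ spheres with a common point can be ordered as $(\bz,z,z')$ with $z,z'\in Z(\bz)$.

\textup{(c)} If $|u|\le\delta$, the tuple $(\bz,z,z'+u)$ is $\delta$-balanced, and $0\le R(\bz,z,z'+u)\le\delta$, then $(\bz,z,z')\in\cT_{C\delta}$.
\end{lemma}

\begin{proof}
For $d=3$ only (c) needs proof, and there we take $y=c(z,z'+u)$. Let $d\ge4$.

(a) Sort by the dyadic sizes of $h$ and $g$, treating all values in $[0,\delta^{1/2}]$ as one size.

(b) Let $y$ be the common point. Choose a set $I$ of $d-3$ indices that maximizes $|\bigwedge_{i\in I}(x_i-y)|$, and let $\bz=(z_i)_{i\in I}$. The maximum equals $\Delta(\bz)\rho(\bz)$. For $j\notin I$ we have $\Delta(\bz)h(z_j)=|\bigwedge_{i\in I}(x_i-x_j)|$. Substituting $x_i-x_j=(x_i-y)-(x_j-y)$ expands this wedge product into $d-2$ terms, each of length at most the maximum.

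(c) By \eqref{params}, $g(z')^2$ and $g(z'+u)^2$ differ by at most $\delta h'/\rho\le d\delta$. So $(\bz,z,z')$ is $C\delta$-balanced. Let $\omega_0\in\operatorname{span}(e,e')$ satisfy $\omega_0\cdot e=s$ and $\omega_0\cdot e'=s(z'+u)$. By \eqref{trace}, $R(\bz,z,z'+u)=\rho^2(1-|\omega_0|^2)$. Hence there is a unit vector $\omega\in\operatorname{span}(e,e')$ with $|\omega-\omega_0|\le\delta/\rho^2$. At $y=c+\rho\omega$, \eqref{trace} gives $|Q_z(y)|\le2d\delta$ and $|Q_{z'+u}(y)|\le2d\delta$.
\end{proof}

The main result of this section is the following.

\begin{proposition}\label{tang}
If $\mu$ is admissible and $0<\gamma<\gamma_0$, then for all $\delta>0$
\[
\int_{\cT_\delta}\frac{d\mu^{d-1}}{\Delta}\lesssim\delta^{\gamma/2}\|\mu\| .
\]
\end{proposition}

\subsection*{Tangent pairs in three dimensions}
We first convert Theorem \ref{chl} into a count of pairs. Points of $\R^3\times\R$ are written $w=(x,t)$.

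\begin{lemma}\label{mink}
Let $0<\gamma<2$, $A\ge1$ and $0<\eta\le r^2$. Let $m$ be a finite measure on a ball of radius $Ar$ in $\R^3\times\R$, and put $I=\iint|w-w'|^{-1-\gamma}\,dm\,dm$. Then the set of pairs with
\[
|w-w'|\ge r/A,\qquad\big||x-x'|^2-|t-t'|^2\big|\le A\eta
\]
has $m\times m$ measure $\lesssim_A r\,\eta^{\gamma/2}(r^2/\eta)^\epsilon I$.
\end{lemma}

\begin{proof}
Scale and translate so that $r=1$, and $|x|\lesssim1$ and $t\approx1$ on the support of $m$. Since $\|m\|^2\lesssim I$, we may assume that $\eta$ is small.

The potential $P(w)=\int(\eta+|w-w'|)^{-1-\gamma}dm(w')$ takes $O(\log(1/\eta))$ dyadic sizes on the support of $m$. Let $m_l$ be the restriction of $m$ to $\{2^l\le P<2^{l+1}\}$, convolved with the normalized indicator function of $B(0,\eta)$. Then $[m_l]_{1+\gamma}\lesssim2^l$ and $2^l\|m_l\|\le I$. Let $\widetilde m=\sum m_l$. By the dual form of Theorem \ref{chl}, for $\lambda\ge1$
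\begin{equation}\label{cone}
\int_{|\xi|\le\lambda}|\widehat{\widetilde m}(\xi,\pm|\xi|)|^2\,d\xi\lesssim\eta^{-\epsilon}\lambda^{2-\gamma/2+\epsilon}I,
\end{equation}
and the same holds for $t\widetilde m$. Consider the kernel
\[
K(x,t)=\int e^{ix\cdot\xi}\,\frac{\sin(t|\xi|)}{|\xi|}\,e^{-\eta^2|\xi|^2}d\xi
=\frac{\pi^{3/2}}{\eta|x|}\Big(e^{-\frac{(|x|-t)^2}{4\eta^2}}-e^{-\frac{(|x|+t)^2}{4\eta^2}}\Big).
\]
We have $tK\ge0$ everywhere, and $tK\gtrsim\eta^{-1}$ if $|x|\approx1$ and $\big||x|-|t|\big|\lesssim\eta$. So the measure in question is
\[
\lesssim\eta\iint(t-t')K(w-w')\,d\widetilde m\,d\widetilde m .
\]
Insert the Fourier representation of $K$, and apply Cauchy--Schwarz and \eqref{cone} on dyadic shells. The region $|\xi|\le1$ contributes $O(\|m\|^2)$ to the double integral, and the shell $|\xi|\approx\lambda$ contributes $O(\eta^{-\epsilon}\lambda^{1-\gamma/2+\epsilon}e^{-c\eta^2\lambda^2}I)$. The total is $O(\eta^{\gamma/2-2\epsilon}I)$.
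\end{proof}

Next we transfer this to sections $\{\omega\cdot e=s\}$ of $S^3$. Put $\kappa=(1-s^2)_+^{1/2}$, and likewise $\kappa'$.

\begin{lemma}\label{S3}
Let $0<\gamma<2$ and $\eta>0$, and let $m$ be a finite measure on $S^3\times\R$. Let $\mathcal P$ be the set of pairs $(e,s),(e',s')$ such that $\kappa\le10\kappa'+\eta^{1/2}$, $\kappa'\le10\kappa+\eta^{1/2}$, and some unit vector $\omega\in\operatorname{span}(e,e')$ satisfies $|\omega\cdot e-s|\le\eta$ and $|\omega\cdot e'-s'|\le\eta$. Then
\[
\iint_{\mathcal P}\frac{dm\,dm}{|e\wedge e'|}\lesssim\eta^{\gamma/2}(1+\eta^{-\epsilon})\iint\frac{dm\,dm}{|e\wedge e'|^{1+\gamma}} .
\]
\end{lemma}

\begin{proof}
Call the integral on the right $I$. Let $\varphi\in[0,\pi/2]$ be the angle between the lines spanned by $e$ and $e'$, and let $A$ be a large constant. The pairs with $\varphi\le2A\eta^{1/2}$ contribute $O(\eta^{\gamma/2}I)$. So it suffices to show that for dyadic $r\ge A\eta^{1/2}$, the pairs in $\mathcal P$ with $r<\varphi\le2r$ have measure $\lesssim r\eta^{\gamma/2-\epsilon}I$.

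Take such a pair. After replacing $(e',s')$ by $(-e',-s')$ if necessary, $e\cdot e'=\cos\varphi$. For some $|\theta_0|\le\pi$ we have $\omega\cdot e=\cos\theta_0$ and $\omega\cdot e'=\cos(\theta_0-\varphi)$. The numbers $|\sin\theta_0|$ and $|\sin(\theta_0-\varphi)|$ are within $2\eta^{1/2}$ of $\kappa$ and $\kappa'$, and their sum is at least $\sin\varphi$. By the hypothesis on $\kappa,\kappa'$, both are therefore $\gtrsim r$. Hence there are $\theta,\theta'\in(-2\pi,2\pi)$ with
\[
\cos\theta=s,\qquad\cos\theta'=s',\qquad|\theta-\theta'-\varphi|\lesssim\eta/r .
\]
In particular $|\cos(\theta-\theta')-e\cdot e'|\lesssim\eta$, and $|\theta-\theta'-\varphi|\le r/100$ if $A$ is large.

Lift $m$ to a measure $\widetilde m$ on the cylinder $S^3\times\R$ by replacing each $(e,s)$ with all points $(\pm e,\theta)$ such that $|\theta|<2\pi$ and $\cos\theta=\pm s$. There are at most eight of these. Give the cylinder the maximum of the geodesic distances in its two factors. Cover it by the balls of radius $\min(1,2r)$ centered at a maximal $r/10$-separated set. These balls have bounded overlap. Each of our lifted pairs lies in one of them, namely in a ball centered within $r/10$ of its midpoint.

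After a rotation of $S^3$ and a translation in $\theta$, such a ball lies in $\{e_4\ge\cos1,\ |\theta|\le1\}$. On this set the conformal map
\[
(e,\theta)\mapsto(x,t)=\frac{(e_1,e_2,e_3,\sin\theta)}{\cos\theta+e_4}
\]
is bi-Lipschitz, and a direct computation gives
\[
|x-x'|^2-|t-t'|^2=\frac{2\,(\cos(\theta-\theta')-e\cdot e')}{(\cos\theta+e_4)(\cos\theta'+e_4')} .
\]
Apply Lemma \ref{mink} to the image of $\widetilde m$ in each ball. Distances on the cylinder are at least $|e\wedge e'|$, so the resulting energies sum to $O(I)$.
\end{proof}

\subsection*{Tangent tuples in $\R^d$}

\begin{proof}[Proof of Proposition \ref{tang}]
By Proposition \ref{simplex}(ii),
\begin{equation}\label{energy}
\int h_{d-1}^{-\gamma}\,\frac{d\mu^{d-1}}{\Delta}\lesssim\|\mu\| .
\end{equation}
This handles the tuples with $h_{d-1}\le2\delta^{1/2}$, and we consider the others. Since $\gamma$ can be increased, we may lose a factor $\delta^{-\epsilon}$.

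Let $d=3$, and let $t,t'$ be the radii of a pair in $\cT_\delta$. For one choice of sign, $|x-x'|=|t\pm t'|+O(\delta)$. Let $m$ be the sum of the images of $\mu$ under the two maps $z\mapsto(x,\pm t)$. For dyadic $r\ge\delta^{1/2}$, apply Lemma \ref{mink} with $\eta=\delta$ on boundedly overlapping balls of radius $Cr$. By \eqref{energy}, the pairs with $r<|x-x'|\le2r$ contribute $O(\delta^{\gamma/2-\epsilon}\|\mu\|)$. Sum over $r$.

Let $d\ge4$ and fix $\bz$. We have
\[
h_{d-1}=h'|e\wedge e'|,\qquad\Delta=\Delta(\bz)\,h\,h_{d-1}.
\]
Suppose that $H<h'\le2H$ with $H$ dyadic. As $h'>2\delta^{1/2}$ and the tuple is balanced, both $h$ and $h'$ lie in $[H/4,5H]$. Let $m$ be the image under $z\mapsto(e,s)$ of $\mu$ restricted to $\{H/4\le h\le5H\}$, and put $\eta=8d\delta/H^2\gtrsim\delta$.

The point of tangency is $y=c+\rho\omega$ with $\omega$ a unit vector in $\operatorname{span}(e,e')$. By \eqref{trace} and $h,h'\le d\rho$, we have $|\omega\cdot e-s|\le\eta$ and $|\omega\cdot e'-s'|\le\eta$. The conditions on $g=h\kappa$ and $g'=h'\kappa'$ show that the pair belongs to $\mathcal P$. By Lemma \ref{S3}, these pairs contribute
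\[
\lesssim\frac{\delta^{\gamma/2-\epsilon}}{\Delta(\bz)}\iint_{h,h'\approx H}\frac{d\mu\,d\mu}{H^{2+\gamma}|e\wedge e'|^{1+\gamma}}
\approx\delta^{\gamma/2-\epsilon}\iint_{h,h'\approx H}h_{d-1}^{-\gamma}\,\frac{d\mu\,d\mu}{\Delta} .
\]
Sum over $H$, integrate in $\bz$, and use \eqref{energy}.
\end{proof}

\subsection*{Multilinear scalar products}
The next lemma plays the role of the scalar product estimate in \cite{Cl}. Let $G^{\bz}_\delta$ be defined like $G_\delta$, with $\mu$ restricted to $Z(\bz)$.

\begin{lemma}\label{scalar}
If $0<\delta\le\delta'\le\frac12$ and $0<\gamma<\gamma_0$, then
\[
\iint\big|G^{\bz}_\delta(y)-G^{\bz}_{\delta'}(y)\big|^2\,d(\mu^y)^{d-3}(\bz)\,dy\lesssim(\delta')^{\gamma/2}\|\mu\| .
\]
Here $\mu^y$ is defined at scale $\delta$. For $d=3$ the left side means $\int|G_\delta-G_{\delta'}|^2$.
\end{lemma}

\begin{proof}
Let $\psi=\phi_\delta-\phi_{\delta'}$. Split $Z(\bz)$ into the classes of Lemma \ref{facts}(a) at scale $\delta'$. By Cauchy--Schwarz, at the cost of a factor $\log^2(1/\delta')$, we may replace the square by the sum of the squares for the individual classes. Expand these and apply Lemma \ref{geom} with $n=d-1$, in which case the power of $\rho$ is zero. We obtain a constant times
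\[
\int\frac1\Delta\Big(\iint_{R(\bz,z+u,z'+u')>0}\psi(u)\psi(u')\,du\,du'\Big)\,d\mu(z)\,d\mu(z')\,d\mu_\delta^{d-3}(\bz),
\]
where $z$ and $z'$ lie in the same class.

The inner integral is at most $4$ in absolute value. Since $\int\psi=0$, it vanishes unless $R(\bz,z+u,z'+u')=0$ for some $|u|,|u'|\le\delta'$. In that case the point $y=c(\bz,z+u,z'+u')$ shows that $(\bz,z,z')$ is $\delta'$-tangent. Now apply Proposition \ref{tang} to $\frac12(\mu+\mu_\delta)$, with a slightly larger $\gamma$.
\end{proof}

\section{Proof of the $L^q$ inequality}\label{proof}

We now prove Proposition \ref{mainprop}. Since $\int G_\delta\lesssim\|\mu\|$, we may assume that $q$ is close to $q_d(\alpha)$. We will use that for a unit sphere $S$ of dimension at least $2$,
\begin{equation}\label{band}
|\{\omega\in S:|\omega\cdot e-s|\le\eta\}|\lesssim\eta .
\end{equation}

\subsection*{The case $\alpha\le d-2$}
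Here $q=k+1+a$ with $0<a<1$ and $a(1-b)<kb$. Apply \eqref{slice} with $n=k+1$ and $F=G_\delta^a$. The sphere $S$ has dimension $d-k-1\ge2$. So by \eqref{trace} and \eqref{band},
\[
\int_SG_\delta(c+\rho\omega)\,d\omega\lesssim\int\min\Big(\frac1\delta,\frac1{\rho h}\Big)d\nu
\lesssim\frac1\rho\int\frac{d\nu}{h+\delta}\lesssim\frac{\log(1/\delta)}\rho\,U_\delta(V).
\]
Since $d-k-2\ge1>a$, Jensen's inequality and Proposition \ref{simplex}(i) give
\[
\int G_\delta^q\lesssim\log(1/\delta)\int U_\delta(V)^a\,\frac{d\nu^{k+1}}{\Delta}\lesssim\log^2(1/\delta)\|\mu\| .
\]

\subsection*{The case $d-2<\alpha\le d-1$}
We use Wolff's circular maximal theorem \cite{W1,W3} in the following form.

\begin{known}\label{wolff}
Let $A\ge1$, and let $m$ be a finite measure on $\R^2\times[1/A,A]$ such that every ball of radius $r\ge\delta$ has measure at most $Dr$. Then
\[
\int_{\R^2}\Big(\delta^{-1}m\{(x,t):\big||y-x|-t\big|\le\delta\}\Big)^{3/2}dy\lesssim_{A,\epsilon}\delta^{-\epsilon}D^{1/2}\|m\| .
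\]
\end{known}

For finite sets of circles with $O(r/\delta)$ elements in each $r$-ball, this is \cite[Theorem 1.7]{PYZ}, or \cite[Theorem 1.11]{Za} with $k=2$. The version for measures follows by Jensen's inequality. Indeed, the weights $m(Q)/(CD\delta)$ on dyadic $\delta$-cubes $Q$ form a convex combination of indicator functions of such sets, because the constraints imposed by nested dyadic cubes define an integral polytope.

We need a version for circles of all sizes on $S^2$.

\begin{lemma}\label{S2}
Let $0<a\le\frac12$ and $\eta>0$, and let $m$ be a finite measure on $S^2\times[-1-\eta,1+\eta]$. Put
\begin{gather*}
F(\omega)=\eta^{-1}m\{(e,s):|\omega\cdot e-s|\le\eta\},\qquad w(s)=\big((1-s^2)_++\eta\big)^{1/2},\\
\mathcal D(e)=\sup_{\min(\eta,1)\le r\le1}r^{-1}m\{(e',s'):|e\wedge e'|\le r\}.
\end{gather*}
Then
\[
\int_{S^2}F^{1+a}\lesssim(1+\eta^{-\epsilon})\int\big(\mathcal D(e)/w(s)\big)^a\,dm .
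\]
\end{lemma}

\begin{proof}
If $\eta\gtrsim1$ this follows from $F\le\|m\|/\eta$ and $\mathcal D\ge\|m\|$. Let $\eta$ be small. Both $\mathcal D$ and $w$ take $O(\log(1/\eta))$ dyadic sizes, so we may restrict $m$ to a set where $\mathcal D\approx D$ and $w\approx w_0$. Replacing $(e,s)$ by $(-e,-s)$, splitting $S^2$ into caps and rotating, we may also assume that $s\ge0$ and $e_3\ge\frac12$. Then
\begin{equation}\label{onedim}
m\{|e-e_0|\le r\}\lesssim Dr\qquad\text{for all $e_0$ and all }r\ge\eta .
\end{equation}
By \eqref{band}, $\int F\lesssim\|m\|$. By H\"older's inequality it is therefore enough to show that $\int F^{3/2}\lesssim\eta^{-\epsilon}(D/w_0)^{1/2}\|m\|$.

Let $A$ be a large constant. If $w_0\le A\eta^{1/2}$, each band lies in a cap of radius $O(w_0)$ about $e$. So $F\lesssim Dw_0/\eta\lesssim D/w_0$, which suffices.

Otherwise $s=\cos\theta$ with $\theta\approx w_0$, and the band lies within $O(\eta/w_0)$ of the circle $\{\omega\cdot e=s\}$. Stereographic projection from the south pole is bi-Lipschitz near these circles. It maps each to the circle with center and radius $(e_1,e_2,\sin\theta)/(\cos\theta+e_3)$, a bi-Lipschitz function of $(e,\theta)$. Dilate the plane by $1/w_0$. We obtain circles of radius $\approx1$ and thickness $\approx\eta/w_0^2$. By \eqref{onedim}, they satisfy the hypothesis of Theorem \ref{wolff} with constant $O(Dw_0)$. Hence $\int F^{3/2}\lesssim\eta^{-\epsilon}\,w_0^2\,w_0^{-3}(Dw_0)^{1/2}\|m\|$, as required.
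\end{proof}

We have $k=d-2$. Decreasing $\alpha$ enlarges the class of admissible measures, and $q_d$ is constant for $b\ge\frac2{2d-3}$. So we may assume that $b\le\frac2{2d-3}$. Then $\gamma_0=kb<1$, and
\[
q=d-1+a,\qquad0<a<\frac{kb}{2-b}\le\frac12 .
\]

\emph{Step 1: selecting tuples.} Fix $y$. By Lemma \ref{facts}(b) and symmetry,
\begin{equation}\label{order}
G_\delta(y)^{d-1}\lesssim\int G^{\bz}_\delta(y)^2\,d(\mu^y)^{d-3}(\bz).
\end{equation}
By Lemma \ref{facts}(a) and Cauchy--Schwarz, the $\delta$-balanced tuples $(\bz,z,z')$ therefore carry a proportion $\gtrsim\log^{-2}(1/\delta)$ of $(\mu^y)^{d-1}$.

At least half of this mass satisfies
\begin{equation}\label{height}
h_{d-1}\le2d\,\rho(\bz,z).
\end{equation}
This is trivial if $d=3$. If $d\ge4$, write $y=c+\rho\omega$ relative to $\bz$. By the symmetry between $z$ and $z'$ we may assume $|e'\wedge\omega|\le|e\wedge\omega|$. Then $h_{d-1}=h'|e\wedge e'|\le2d\rho|e\wedge\omega|=2d\,\rho(\bz,z)$.

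From now on $\bw$ denotes the first $d-2$ spheres, and $\rho,c,h,e,s$ are taken relative to $\bw$. Let $Y(\bw)$ be the set of spheres $z$ with $0<h\le2d\rho$ such that, for some $|u|\le\delta$, the tuple $(\bw,z+u)$ is $\delta$-balanced and $R(\bw,z+u)\ge0$. Put
\[
B_{\bw}(y)=\int_{Y(\bw)}\phi_\delta(Q_z(y))\,d\mu(z).
\]
We have shown that $G_\delta^{d-1}\lesssim\log^2(1/\delta)\int B_{\bw}\,d(\mu^y)^{d-2}$. By H\"older's inequality, $G_\delta^q\lesssim\delta^{-\epsilon}\int B_{\bw}^{1+a}\,d(\mu^y)^{d-2}$. So \eqref{slice} gives
\begin{equation}\label{step1}
\int G_\delta^q\lesssim\delta^{-\epsilon}\int\frac{\rho}{\Delta(\bw)}\int_{S^2}B_{\bw}(c+\rho\omega)^{1+a}\,d\omega\,d\mu_\delta^{d-2}(\bw).
\end{equation}

\emph{Step 2: the estimate on $S^2$.} Split $B_{\bw}$ into the part $B_0$ where $h\le\delta$ and $O(\log(1/\delta))$ parts $B_H$ where $H<h\le2H$, $H\ge\delta$. By \eqref{flats}, $B_0\lesssim1$, and so $B_0^{1+a}\lesssim B_0\le\int h^{-1}d\nu$. By Proposition \ref{simplex}(ii) with $\gamma=0$, this part contributes $O(\|\mu\|)$ to the integral in \eqref{step1}.

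For $B_H$, put $\eta=\delta/(\rho H)$. Let $m$ be the image under $z\mapsto(e,s)$ of the corresponding part of $\mu$. By \eqref{params} it is carried by $\{|s|\le1+\eta\}$, and by \eqref{trace} we have $B_H(c+\rho\omega)\le F(\omega)/(\rho H)$.

Let $W$ be the affine span of the centers of $(\bw,z)$. A center with $h'\le2H$ and $|e\wedge e'|\le r$ lies within $2Hr$ of $W$. Since $H\min(\eta,1)\gtrsim\delta$, it follows that $\mathcal D(e)\lesssim H\,U_\delta(W)$. Also, by \eqref{params},
\[
\rho\,w(s)\approx\sigma:=\big(R(\bw,z)_++\delta\rho/h\big)^{1/2}.
\]
Lemma \ref{S2} now gives
\[
\rho\int_{S^2}B_H^{1+a}\lesssim\delta^{-\epsilon}\int_{Y(\bw)}\Big(\frac{U_\delta(W)}{\sigma}\Big)^a\frac{d\mu(z)}{h} .
\]
Since $\Delta(\bw)h=\Delta(\bw,z)$, it remains to prove that
\begin{equation}\label{step2}
\iint_{z\in Y(\bw),\ h>\delta}\Big(\frac{U_\delta(W)}{\sigma}\Big)^a\,\frac{d\mu(z)\,d\mu_\delta^{d-2}(\bw)}{\Delta(\bw,z)}\lesssim\delta^{-\epsilon}\|\mu\| .
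\end{equation}

\emph{Step 3: small circles are rare.} In \eqref{step2} we have $\delta/(2d)\le\sigma^2\lesssim1$. If $u$ is as in the definition of $Y(\bw)$, then $0\le R(\bw,z+u)\le\sigma^2$ by \eqref{params}. So $(\bw,z)\in\cT_{C\sigma^2}$ by Lemma \ref{facts}(c).

Because $a<kb-a(1-b)$, we can choose $\gamma<kb$ and $a<\beta<kb/(1-b)$ with $\gamma(1-a/\beta)\ge a$. Fix a dyadic $\sigma_0$. Use H\"older's inequality, Proposition \ref{simplex}(i), and Proposition \ref{tang} for $\frac12(\mu+\mu_\delta)$. The part of \eqref{step2} where $\sigma\approx\sigma_0$ is
\[
\lesssim\sigma_0^{-a}\big(\log(1/\delta)\|\mu\|\big)^{a/\beta}\big(\sigma_0^\gamma\|\mu\|\big)^{1-a/\beta}\lesssim\log(1/\delta)\|\mu\| .
\]
There are $O(\log(1/\delta))$ values of $\sigma_0$, and \eqref{step2} follows.

\subsection*{The case $\alpha>d-1$}
As before we may assume that $b\le\frac1{d-1}$. Then $\gamma_0=1+(d-2)b\le2-b$, and
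\[
q=d-1+a,\qquad0<a<\frac{\gamma_0}{2-b}\le1 .
\]
Fix $\gamma$ with $a(2-b)<\gamma<\gamma_0$. We compare $G_\delta$ with $G_{K\delta}$, where $K\ge2$ is a large constant and $K\delta\le\frac12$. Constants $C$, $c_0$ are independent of $K$, and constants $C_K$ may depend on it.

\emph{Step 1: points where the finer scale dominates.} Let $\Omega=\{G_{K\delta}\le c_0G_\delta\}$. Inequality \eqref{order} holds here too, and $G^{\bz}_{K\delta}\le G_{K\delta}$. Hence
\[
G_\delta^{d-1}\le C\int|G^{\bz}_\delta-G^{\bz}_{K\delta}|^2\,d(\mu^y)^{d-3}+C\,G_{K\delta}^2G_\delta^{d-3}.
\]
If $c_0$ is small, the last term can be absorbed on $\Omega$. By Lemma \ref{scalar},
\begin{equation}\label{new}
\int_\Omega G_\delta^{d-1}\le C_K\delta^{\gamma/2}\|\mu\| .
\end{equation}

\emph{Step 2: very rich points.} Let $A$ be the constant of Lemma \ref{transv} in the appendix, and put $r=A(K\delta)^{1/2}$. By \eqref{flats}, the spheres centered within $r$ of a given hyperplane have $\mu^y$ measure at most $Cr^b/\delta$. Put $\Lambda=2dCr^b/\delta=C_K\delta^{b/2-1}$, and suppose that $G_\delta(y)\ge\Lambda$. Then at least half of the mass of $(\mu^y)^d$ is carried by tuples in which each vector $x_i-y$ has distance at least $r$ from the linear span of the others. Integrating in $y$, and applying Lemma \ref{transv} with $\delta'=K\delta$ to each $d$-tuple of spheres, we get
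\begin{equation}\label{rich}
\int_{G_\delta\ge\Lambda}G_\delta^d\le C\int G_{K\delta}^d .
\end{equation}

\emph{Step 3: iteration.} Split $\R^d$ into the complement of $\Omega$, the set where $G_\delta\ge\Lambda$, and the rest. By \eqref{rich} and \eqref{new},
\[
\int G_\delta^d\le C\int G_{K\delta}^d+C_K\delta^{-\theta}\|\mu\|,\qquad\theta=\frac{2-b-\gamma}2>0 .
\]
Choose $K$ with $CK^{-\theta}\le\frac12$. For $\delta>1/(2K)$ we trivially have $\int G_\delta^d\le C_K\|\mu\|$. Iterating, we obtain $\int G_\delta^d\lesssim\delta^{-\theta}\|\mu\|$ for all $\delta$.

Now let $K$ be arbitrary again. H\"older's inequality between this bound and \eqref{new} gives
\[
\int_\Omega G_\delta^q\le C_K\delta^{(1-a)\gamma/2-a\theta}\|\mu\|=C_K\delta^{(\gamma-a(2-b))/2}\|\mu\|\le C_K\|\mu\| .
\]
Therefore $\int G_\delta^q\le C\int G_{K\delta}^q+C_K\|\mu\|$. Choosing $K$ with $CK^{-\epsilon}\le\frac12$ and iterating gives $\int G_\delta^q\lesssim\delta^{-\epsilon}\|\mu\|$.

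\subsection*{Putting it together}
The three cases prove Proposition \ref{mainprop}. Only Lemma \ref{L2} remains.

\begin{proof}[Proof of Lemma \ref{L2}]
For $d=3$ this is Lemma \ref{scalar}. Let $d\ge4$, $\psi=\phi_\delta-\phi_{2\delta}$ and $r=|x-x'|$. By Lemma \ref{geom} with $n=2$,
\[
\int\psi(Q_z)\psi(Q_{z'})\,dy=\frac{C}{r}\iint\psi(u)\psi(u')\,R(z+u,z'+u')_+^{\frac{d-3}2}\,du\,du' .
\]
Explicitly,
\[
R(z+u,z'+u')=\tau+u-\Big(\frac{r^2+\tau+u-\tau'-u'}{2r}\Big)^2,
\]
so $R_+$ is bounded and $O(1/r)$-Lipschitz in $u'$. Since $\int\psi=0$ and $\frac{d-3}2\ge\frac12$, the scalar product is $O(\delta^{\epsilon_0}r^{-1-\epsilon_0})$ for any $0<\epsilon_0\le\frac12$. If $1+\epsilon_0<\alpha$, its integral against $\mu\times\mu$ is $O(\delta^{\epsilon_0}\|\mu\|)$.
\end{proof}

This finishes the proof of Theorem \ref{main}.

\section{Appendix: two geometric lemmas}

\begin{proof}[Proof of Lemma \ref{geom}]
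Write $y=c+\rho\omega$ with $c\in V$, $\rho>0$ and $\omega\in S$, and put $R=\rho^2$. Then $dy=\frac12\rho^{d-n-1}\,dc\,dR\,d\omega$, and
\[
u_i:=Q_{z_i}(y)=|c-x_i|^2+R-\tau_i .
\]
The differences $u_i-u_1$, $2\le i\le n$, are affine functions of $c$ alone, with gradients $2(x_1-x_i)$. Also $\partial u_1/\partial R=1$. Hence $(c,R)\mapsto u$ is a diffeomorphism from $V\times\R$ to $\R^n$ with Jacobian $2^{n-1}\Delta$. Its inverse sends $u$ to the values of $c$ and $R$ at $(z_1+u_1,\dots,z_n+u_n)$. Changing variables gives the formula.
\end{proof}

The second lemma says that a transversal intersection of $d$ annuli is already visible at a coarser scale.

\begin{lemma}\label{transv}
There is a constant $A=A(d)$ with the following property. Let $0<\delta\le\delta'$, and let $z_1,\dots,z_d$ be spheres. Suppose there is a point $y_0$ such that $|Q_{z_i}(y_0)|\le\delta$ for all $i$, and each vector $x_i-y_0$ has distance at least $A(\delta')^{1/2}$ from the linear span of the others. Then
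\[
\int\prod_{i=1}^d\phi_\delta(Q_{z_i}(y))\,dy\le C_d\int\prod_{i=1}^d\phi_{\delta'}(Q_{z_i}(y))\,dy .
\]
\end{lemma}

\begin{proof}
Put $r=A(\delta')^{1/2}$, $\mathbf Q=(Q_{z_1},\dots,Q_{z_d})$ and $L=D\mathbf Q(y_0)$. The rows of $L$ are $2(y_0-x_i)$, so the columns of $L^{-1}$ have length at most $1/(2r)$. Moreover $\|D\mathbf Q(y)-L\|\le2\sqrt d\,|y-y_0|$. On the ball $B=B(y_0,r/2d)$ we therefore have $\|L^{-1}D\mathbf Q-I\|\le\frac12$.

It follows that $\mathbf Q$ is injective on $B$, with Jacobian comparable to $|\det L|$, and that $\mathbf Q(B)$ contains a ball of radius $c_dr^2$ about $\mathbf Q(y_0)$. If $A$ is large, this ball contains $[-\delta',\delta']^d$. So the integral on the right is $\gtrsim|\det L|^{-1}$.

The centers are affinely independent. Hence two points with the same image under $\mathbf Q$ are equal, or are mirror images in the hyperplane through the centers. Thus $\mathbf Q^{-1}([-\delta,\delta]^d)$ is the union of its part in $B$ and the reflection of that part. So the integral on the left is $\lesssim|\det L|^{-1}$.
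\end{proof}

\end{document}
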